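# The zero diffusion–dispersion limit in the balanced regime: kinetic relation, uniqueness and convergence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the limit as $\varepsilon\to0$ of $u_t+f(u)_x=\varepsilon u_{xx}+\alpha\varepsilon^2u_{xxx}$ for non-convex $f$. For $f(u)=u^3$, every $\alpha>0$, and arbitrarily large finite-energy data of bounded variation, the whole family converges to a unique nonclassical solution. Its shocks obey the kinetic relation of Jacobs, McKinney and Shearer. For an arbitrary smooth flux and either sign of $\alpha$, the limit is Kruzhkov's solution once $|\alpha|$ is below a threshold independent of $\varepsilon$. We deduce large-time convergence to Riemann solutions for large perturbations.

## 1. Introduction

Consider
$$u_t+f(u)_x=\varepsilon u_{xx}+\alpha\varepsilon^2u_{xxx},\qquad u(0,\cdot)=u_0^\varepsilon,\qquad 0<\varepsilon\le1. \tag{1.1}$$
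Do the solutions $u^\varepsilon$ converge as $\varepsilon\to0$, and which weak solution of $u_t+f(u)_x=0$ do they select? By scaling, this includes the question of which Riemann solution governs the large-time behaviour when $\varepsilon=1$.

### 1.1 Previous results

*Compactness.* Under various growth conditions on $f$, subsequences converge to weak solutions (Schonbek [S], Hayes–LeFloch [HL], Kondo–LeFloch [KL]). The limit has been identified as Kruzhkov's solution when the dispersion coefficient is $o(\varepsilon^2)$ [KL], and for strictly convex $f$, where one entropy inequality suffices [P, DOW].

*Travelling waves.* For $f=u^3$ and $\alpha>0$, Jacobs, McKinney and Shearer [JMS] found travelling waves that violate Oleinik's condition and built a nonclassical Riemann solver from them. This is the basic example in the theory of kinetic relations [HL, L]. The uniqueness theorem of [BLP] for nonclassical solutions assumes that a continuous semigroup exists. Kondo and LeFloch, working with Lipschitz fluxes, conjectured that the whole sequence converges in the balanced regime. They added that "proving it would be very challenging since it requires a uniqueness result of nonclassical entropy solutions" [KL, after Theorem 2.2].

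*Stability of particular waves.* For the cubic flux there are small-perturbation results for certain undercompressive shocks [HZ, D], for monotone shocks [DYZZ], and for a shock–rarefaction composite wave with small $\alpha<0$ and restricted wave strengths (Eun–Han–Kim [EHK]). Large perturbations of shocks are treated in [CEKS] for the quadratic flux.

To my knowledge, it was not known that limits of (1.1) obey the kinetic relation or that the whole family converges, even for general Riemann data.

### 1.2 The cubic flux

Let $f(u)=u^3$ and $\alpha>0$, and put
$$a=\tfrac13\sqrt{2/\alpha}.$$
A Rankine–Hugoniot jump with $u_l>u_r$ is *admissible* if
$$u_r\ge\max(-u_l/2,\,-a)\qquad\text{or}\qquad u_r=a-u_l. \tag{1.2}$$
A jump with $u_l<u_r$ is admissible if $(-u_l,-u_r)$ is. This is the closure of the set of jumps having a travelling wave [JMS]. The second alternative is the *kinetic relation*. For $u_l>2a$ it gives undercompressive shocks.

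The following notion of solution encodes (1.2) without using traces.

**Definition.** A function $u\in L^5_{\rm loc}((0,\infty)\times\mathbb R)$ is an *$a$-solution* with datum $u_0$ if there is a function $h$, uniformly continuous on each strip $[0,T]\times\mathbb R$, such that
$$h_x=u,\qquad h_t=-u^3,\qquad \partial_xh(0,\cdot)=u_0$$
in distributions, and the following hold for $t>0$ and all smooth $\phi$:

- **(E)** $\ (u^2/2)_t+(3u^4/4)_x\le0$ in distributions;
- **(K₊)** $\ (\phi_x+a)(\phi_t+\phi_x^3)\le0$ at every local maximum of $h-\phi$;
- **(K₋)** $\ (\phi_x-a)(\phi_t+\phi_x^3)\le0$ at every local minimum of $h-\phi$.

The definition is invariant under $u\mapsto-u$. Condition (K₊) is the Crandall–Lions subsolution inequality at slopes above $-a$, and the *reverse* inequality at slopes below $-a$. The term "viscosity solution" will always have its usual meaning [CL].

Fix $u_\pm\in\mathbb R$ and a smooth function $\beta$ equal to $u_\pm$ for $\pm x\ge1$. Assume
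$$\sup_\varepsilon\Big(\|u_0^\varepsilon-\beta\|_{L^2\cap L^4}+\varepsilon\|\partial_xu^\varepsilon_0\|_{L^2}\Big)<\infty,\qquad u_0^\varepsilon\to u_0\ \text{ in }\mathcal D'. \tag{1.3}$$
For example, one can mollify any $u_0\in\beta+L^2\cap L^4$ at scale $\varepsilon$.

**Theorem A (convergence).** *Let $f=u^3$ and $\alpha>0$, and assume (1.3).*

1. *The family $u^\varepsilon$ is precompact as $\varepsilon\to0$ in $L^p_{\rm loc}([0,\infty)\times\mathbb R)$ for $p<6$. Every limit is an $a$-solution with datum $u_0$.*
2. *If $u_0$ has bounded variation, the whole family converges. The limit depends only on $u_0$ and $\alpha$.*

**Theorem B (uniqueness and kinetic relation).**

1. *Suppose that $u_0$ has bounded variation or, more generally, that $u_0-c_0$ changes sign finitely many times for some $|c_0|\le a/2$. Then there is at most one $a$-solution with datum $u_0$.*
2. *Every jump of an $a$-solution is admissible. Here a jump is a point $z_0$ at which $u(z_0+r\,\cdot)$ converges in $L^5_{\rm loc}$, as $r\to0$, to two different constants separated by a line.*
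3. *A bounded $BV_{\rm loc}$ weak solution whose jumps are $\mathcal H^1$-almost all admissible is an $a$-solution.*

Thus the limit in A(2) coincides with any $BV$ solution having the same datum and obeying (1.2). There is no smallness assumption on $\alpha$ or on the data.

### 1.3 General fluxes

**Theorem C.** *There is an absolute constant $c_*>0$ with the following property. Let $f$ be smooth, let $\Delta=m_+-m_->0$, and let $M>0$ bound $|f''|$ on $[m_--\Delta,m_++\Delta]$. Suppose that*
$$m_-\le u_0^\varepsilon\le m_+,\qquad \varepsilon|\partial_xu_0^\varepsilon|\le M\Delta^2,\qquad |\alpha|M\Delta\le c_*, \tag{1.4}$$
*where $\alpha$ has either sign and may depend on $\varepsilon$. Then (1.1) has a global solution, and*
$$m_--\Delta/2\le u^\varepsilon\le m_++\Delta/2. \tag{1.5}$$
*If $u_0^\varepsilon\to u_0$ weak-$*$, then $u^\varepsilon$ converges weak-$*$ to the Kruzhkov solution with datum $u_0$. If $f$ is not affine on any interval, the convergence holds in $L^p_{\rm loc}$ for all $p<\infty$.*

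So the condition that the dispersion be $o(\varepsilon^2)$ is unnecessary. Some threshold is needed, and for the cubic flux we find it exactly.

**Corollary D.** *In Theorem A(2), the limit is Kruzhkov's solution whenever $\alpha(\operatorname{osc}u_0)^2\le2$. The constant $2$ is optimal.*

**Corollary E (large time).** *Let $U$ solve (1.1) with $\varepsilon=1$ and datum $U_0$. In each of the following cases, $U(t,t\xi)\to R(\xi)$ in $L^2_{\rm loc}(d\xi)$ as $t\to\infty$.*

1. *$f=u^3$, $\alpha>0$, $U_0\in\beta+H^1$ is arbitrary, and $R(x/t)$ is the Riemann solution of [JMS] joining $u_-$ to $u_+$.*
2. *$f$ is not affine on any interval, $U_0$ satisfies (1.4), $U_0(\pm\infty)=u_\pm$, and $R(x/t)$ is Oleinik's Riemann solution.*

Case 2 covers the wave pattern of [EHK] with any ratio of wave strengths and with large perturbations, provided the dispersion satisfies (1.4). It describes the solution on the hyperbolic scale and, unlike [EHK], does not resolve the shock profile.

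We do not treat $f=u^3$ with $\alpha<0$ beyond (1.4), nor uniqueness for data outside B(1).

## 2. An exponential test in place of the maximum principle

Write $\delta=\alpha\varepsilon^2$ and $\mathcal L=\varepsilon\partial_x^2+\delta\partial_x^3$. In this section $\alpha$ stays bounded. For smooth $\eta$ and $v$,
$$\mathcal L\eta(v)=\eta'(v)\mathcal Lv+\varepsilon\eta''(v)v_x^2+\tfrac32\delta\big(\eta''(v)v_x^2\big)_x-\tfrac12\delta\eta'''(v)v_x^3. \tag{2.1}$$

Let $h^\varepsilon$ be the potential of $u^\varepsilon$:
$$h^\varepsilon_x=u^\varepsilon,\qquad h^\varepsilon_t+f(h^\varepsilon_x)=\mathcal Lh^\varepsilon,\qquad h^\varepsilon(0,0)=0.$$
In both of our settings we will prove
$$\sup_{\varepsilon,\ t\le T,\ x}\ \int_x^{x+1}\big(|u^\varepsilon|^2+|f(u^\varepsilon)|\big)\,dy<\infty. \tag{2.2}$$
This gives $|h^\varepsilon(t,x)-h^\varepsilon(t,y)|\le C|x-y|^{1/2}$ for $|x-y|\le1$. It also shows that the spatial mollification of $h^\varepsilon$ at scale $r\le1$ has time derivative $O(r^{-3})$. Hence the $h^\varepsilon$ have a common modulus of continuity on $[0,T]\times\mathbb R$. Along a subsequence, $h^\varepsilon\to h$ locally uniformly, with $h$ uniformly continuous on strips.

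**Lemma 2.1.** *Assume (2.2), and let $\ell>0$. Suppose $h-\phi$ has a strict local maximum at $z_0=(t_0,x_0)$, with $t_0>0$. Put $p=u^\varepsilon-\phi_x$ and*
$$P=f(\phi_x+p)-f(\phi_x)-f'(\phi_x)p+\ell p^2-\tfrac12\alpha\ell^2p^3 .$$
*In any prescribed neighbourhood of $z_0$ there are probability measures $\mu_\varepsilon$ such that*
$$\big(\phi_t+f(\phi_x)\big)(z_0)=-\lim_{\varepsilon\to0}\int P\,d\mu_\varepsilon .$$

*Proof.* Assume $(h-\phi)(z_0)=0$, and use the Hopf–Cole type weight $Z=\exp(\ell(h^\varepsilon-\phi)/\varepsilon)$. By (2.1) with $v=h^\varepsilon-\phi$,
$$Z_t+f'(\phi_x)Z_x-\mathcal LZ+\tfrac32\alpha\ell^2(p^2Z)_x=-\frac\ell\varepsilon\,Z\,\big(\phi_t+f(\phi_x)-\mathcal L\phi+P\big). \tag{2.3}$$
Choose a cutoff $\chi\ge0$, equal to $1$ near $z_0$, whose support is so small that $h-\phi<0$ on $\operatorname{supp}\chi\setminus\{z_0\}$. Let
$$I_\varepsilon=\iint\chi Z,\qquad d\mu_\varepsilon=I_\varepsilon^{-1}\chi Z\,dx\,dt.$$
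By uniform convergence of $h^\varepsilon$, these measures concentrate at $z_0$. Also, for some $\theta>0$ and all small $\varepsilon$, we have $Z\le e^{-2\theta/\varepsilon}$ on $\operatorname{supp}\nabla\chi$ and $I_\varepsilon\ge e^{-\theta/\varepsilon}$.

Multiply (2.3) by $\chi$ and integrate by parts. Since $p$ is bounded in $L^2_{\rm loc}$, the left side becomes
$$-\iint\chi\,\big(f'(\phi_x)\big)_xZ+O(e^{-2\theta/\varepsilon})=O(I_\varepsilon).$$
Therefore $\int(\phi_t+f(\phi_x)-\mathcal L\phi+P)\,d\mu_\varepsilon=O(\varepsilon)$, which proves the lemma. ∎

For $f=u^3$ and $\alpha>0$, choose $\ell=3a=\sqrt{2/\alpha}$. The cubic terms cancel exactly, leaving
$$P=3(\phi_x+a)\,p^2. \tag{2.4}$$
This cancellation is the source of the kinetic relation.

We also need the standard compensated compactness argument [T, S].

**Lemma 2.2.** *Suppose $f$ is not affine on any interval, (2.2) holds, and $\varepsilon(u^\varepsilon_x)^2+\varepsilon^3(u^\varepsilon_{xx})^2$ is bounded in $L^1_{\rm loc}(\{t>0\})$. Then a subsequence of $u^\varepsilon$ converges almost everywhere.*

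*Proof.* For $\eta'\in C_c^\infty$ and $q'=\eta'f'$,
$$\eta(u)_t+q(u)_x=\big(\eta'(u)(\varepsilon u_x+\delta u_{xx})\big)_x-\eta''(u)u_x(\varepsilon u_x+\delta u_{xx}).$$
The first term on the right tends to $0$ in $H^{-1}_{\rm loc}$, and the second is bounded in $L^1_{\rm loc}$. Since $\eta$ and $q$ are bounded, Murat's lemma makes the left side precompact in $H^{-1}_{\rm loc}$.

Apply the div–curl lemma to the entropies with $\eta'=\psi$ and $\eta'=\psi f'$, where $0\le\psi\in C_c^\infty$. At almost every point, the Young measure $\nu$ satisfies
$$\iint\Big[\int_v^w\psi\int_v^w\psi f'^2-\Big(\int_v^w\psi f'\Big)^2\Big]\,d\nu(v)\,d\nu(w)=0.$$
By Cauchy–Schwarz the integrand is nonnegative. It is positive if $v\ne w$ and $\psi>0$ between $v$ and $w$. Taking a sequence of $\psi$ whose positivity sets exhaust $\mathbb R$ shows that $\nu$ is a Dirac mass. ∎

## 3. Proof of Theorem A(1)

The semigroup $e^{t\mathcal L}$ has the same $L^2$ smoothing as the heat semigroup. Duhamel's formula therefore gives a local solution in $\beta+H^1$, belonging to $\beta+H^\infty$ for $t>0$. The estimate below makes it global.

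Write $u=u^\varepsilon$ and $e=\frac14u^4+\frac\delta2u_x^2$. Applying (2.1) to $u$ and $u_x$ gives
$$(\tfrac12u^2)_t+\big(\tfrac34u^4+\tfrac32\delta u_x^2\big)_x=\mathcal L(\tfrac12u^2)-\varepsilon u_x^2, \tag{3.1}$$
$$e_t+\big(\tfrac12u^6+6\delta u^2u_x^2+\tfrac32\delta^2u_{xx}^2\big)_x=\mathcal Le-3\varepsilon u^2u_x^2-\varepsilon\delta u_{xx}^2. \tag{3.2}$$
Both fluxes are nonnegative. Put $\Phi(u)=\frac12u^2+\frac14u^4$ and
$$\mathcal E=\Phi(u)-\Phi(\beta)-\Phi'(\beta)(u-\beta)+\tfrac\delta2u_x^2 .$$
This is comparable to $(u-\beta)^2+(u-\beta)^4+\delta u_x^2$.

As in Kato's local smoothing estimate [K], take a smooth nonincreasing weight $1\le\omega\le2$ with $\omega'$ compactly supported. Add (3.1) and (3.2), subtract $\Phi'(\beta)$ times (1.1), and integrate against $\omega$. The boundary terms at infinity are constants. The other error terms are supported in $\operatorname{supp}\omega'\cup[-1,1]$ and are bounded by $C(1+u^4+\delta u_x^2)$. Hence
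$$\frac d{dt}\int\omega\mathcal E+\frac12\int|\omega'|u^6+\int\big(\varepsilon u_x^2+\varepsilon\delta u_{xx}^2\big)\le C\Big(1+\int\omega\mathcal E\Big).$$
By Gronwall's inequality and (1.3), for all $T$ and $R$,
$$\sup_{t\le T}\int\mathcal E+\int_0^T\!\!\int_{-R}^Ru^6+\int_0^T\!\!\int\big(\varepsilon u_x^2+\varepsilon^3u_{xx}^2\big)\le C_{T,R}. \tag{3.3}$$

Thus (2.2) and Lemma 2.2 apply. Along a subsequence, $u^\varepsilon\to u$ in $L^p_{\rm loc}$ for $p<6$, and $h^\varepsilon\to h$ locally uniformly. The limit satisfies $h_x=u$, $h_t=-u^3$ and $h(0,x)=\int_0^xu_0$. Since $\delta(u_x^\varepsilon)^2\to0$ in $L^1_{\rm loc}$, (3.1) gives (E).

To prove (K₊), make the maximum strict by adding $|z-z_0|^2$ to $\phi$. If $\phi_x(z_0)=-a$, there is nothing to prove. Otherwise (2.4) shows that $(\phi_x(z_0)+a)P\ge0$ near $z_0$, and Lemma 2.1 gives (K₊). Condition (K₋) follows by symmetry. ∎

Theorem A(2) follows from A(1) and B(1).

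## 4. Jumps: proof of Theorem B(2) and B(3)

For an entropy pair $(\eta,q)$ of the cubic flux, set
$$B_\eta(v,w)=(v-w)\big(q(v)-q(w)\big)-\big(\eta(v)-\eta(w)\big)(v^3-w^3).$$
This is symmetric in $v$ and $w$. Direct factorization gives
$$B_\eta(v,w)=\tfrac14(v-w)^4(v+w)\qquad\text{for }\eta(v)=v^2/2, \tag{4.1}$$
$$B_\eta(v,w)=(v-k)(k-w)(v-w)(v+w+k)\qquad\text{for }\eta(v)=(v-k)_+,\quad w\le k\le v. \tag{4.2}$$
In the second case, $B_\eta=0$ when $v$ and $w$ lie on the same side of $k$.

**A single jump.** Consider a Rankine–Hugoniot step with $u_l>u_r$, and let $u_*=-u_l-u_r$. By (4.1), condition (E) is equivalent to $u_*\le0$.

The potential is a concave wedge. A test function touching it on the edge must touch from above, with $\phi_x=c\in[u_r,u_l]$ and
$$\phi_t+\phi_x^3=(c-u_l)(c-u_r)(c-u_*).$$
So (K±) says that no $c\in(u_r,u_l)$ lies strictly between $-a$ and $u_*$. Under (E), both $-a$ and $u_*$ are less than $u_l$. The condition then reads: $u_*=-a$, or $u_r\ge\max(u_*,-a)$. This is (1.2). Conversely, (1.2) implies $u_*\le0$.

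By symmetry, *a step satisfies (E) and (K±) if and only if it is admissible.*

**Proof of B(2).** The rescaled potentials $r^{-1}(h(z_0+r\,\cdot)-h(z_0))$ have $x$-derivatives converging in $L^5_{\rm loc}$ and $t$-derivatives converging in $L^{5/3}_{\rm loc}$. Since $\frac15+\frac35<1$, the anisotropic Morrey inequality gives locally uniform convergence. Conditions (E) and (K±) are scale invariant and pass to this limit. So the limiting step is admissible. ∎

**Proof of B(3).** The potential $h$ is Lipschitz, and Vol'pert's chain rule gives (E). By the structure theorem for $BV$ functions, for almost every $t$, every point $(t,x)$ is an approximate continuity point or an admissible jump.

Suppose $h-\phi$ has a strict local maximum at $(t_0,x_0)$, with $(\phi_x+a)(\phi_t+\phi_x^3)>0$ nearby. For small $r$ let
$$m(t)=\max_{|x-x_0|\le r}(h-\phi)(t,x).$$
This function is Lipschitz, and its maximizers are interior for $t$ near $t_0$.

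For almost every such $t$, blow up at a maximizer. The limit is the potential of a constant or of an admissible step. It is touched from above by the linear function with gradient $(\phi_t+m'(t),\phi_x)$. Hence
$$(\phi_x+a)(\phi_t+m'+\phi_x^3)\le0.$$
So $m'$ has a fixed strict sign almost everywhere near $t_0$, although $m$ has a local maximum at $t_0$. This contradiction proves (K₊), and (K₋) follows by symmetry. ∎

## 5. Uniqueness: proof of Theorem B(1)

Nonclassical solutions do not depend monotonically on their data. We will instead recover the solution near a transition from two classical problems, solved one after the other.

For a rectangle $[t_1,t_2]\times[x_1,x_2]$, call the sides $t=t_1$ and $x=x_1$ the *inflow boundary*, and the other two sides the *outflow boundary*. Sides at infinity are omitted. For $k\in\mathbb R$ write
$$w^k=h-kx+k^3t.$$

### 5.1 A comparison lemma

**Lemma 5.1.** *Let $D=(0,T)\times(x_1,x_2)$ with $-\infty\le x_1<x_2<\infty$, and let $\Omega\subset D$ be open. Let $h_1,h_2$ be uniformly continuous on $\overline D$ and viscosity solutions of $h_t+h_x^3=0$ in $\Omega$. If they agree on $D\setminus\Omega$ and on the inflow boundary, then $h_1=h_2$.*

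*Proof.* This is the usual doubling argument [CL]. The difference $h_1-h_2$ is bounded. Suppose it is positive somewhere. For small $\theta>0$, the function
$$g=h_1-\frac\theta{T-t}-\frac\theta{x_2-x}$$
still exceeds $h_2$ somewhere. Since $p\mapsto p^3$ is increasing, $g_t+g_x^3\le-\theta/T^2$ in $\Omega$ in the viscosity sense.

Maximize $g(z)-h_2(z')-n|z-z'|^2-\kappa\sqrt{1+x^2}$. For small $\kappa>0$ the maximum has a fixed positive lower bound, and $|z-z'|\le Cn^{-1/2}$. For large $n$, both points avoid the outflow boundary and satisfy $h_1>h_2$, so both lie in $\Omega$. The viscosity inequalities give
$$(p+\kappa')^3-p^3\le-\theta/T^2,\qquad |p|\le Cn^{1/2},\quad|\kappa'|\le\kappa.$$
Fixing $n$ and letting $\kappa\to0$ gives a contradiction. ∎

### 5.2 Oscillation about the levels $|k|\le a$

An ordered finite sequence of points is *alternating* for a continuous function if the successive increments of the function are nonzero and alternate in sign. The *lap number* is the supremum of the number of increments in such sequences. For a nonconstant function on $\mathbb R$, it is the least number of intervals of monotonicity that cover $\mathbb R$.

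The next proof adapts the classical lap number argument; see [M].

**Lemma 5.2.** *Let $u$ be an $a$-solution.*

1. *For $|k|\le a$, one has $\partial_t|u-k|+\partial_x|u^3-k^3|\le0$.*
2. *For $|k|<a$, the lap number of $w^k(t,\cdot)$ is nonincreasing in $t\ge0$.*

*Proof.* Write $w=w^k$. Let $D$ be a compact rectangle in case 1, and the strip $[t_1,t_2]\times\mathbb R$ in case 2.

*Step 1: every component of $\{w>\lambda\}\cap D$ or $\{w<\lambda\}\cap D$ meets the inflow boundary.* By symmetry it suffices to treat a component $\Omega$ of the first set. Suppose it misses the inflow boundary. Note that $w=\lambda$ on $\overline\Omega\setminus\Omega$.

For a rectangle and small $\theta>0$, the function
$$w-\lambda-\frac\theta{t_2-t}-\frac\theta{x_2-x}$$
has a positive maximum over $\overline\Omega$, attained at an interior point of $\Omega$. The corresponding test function for $h$ has $\phi_x>k\ge-a$ and $\phi_t>-k^3$. This contradicts (K₊).

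For a strip, $w-\lambda$ is bounded on $\Omega$. Indeed, $w$ is uniformly continuous, and moving backward in time from any point of $\Omega$ one leaves $\Omega$. Replace $\theta/(x_2-x)$ by $\kappa\sqrt{1+x^2}$. At the maximum, $|\phi_x-k|\le\kappa$ and $\phi_t+k^3\ge\theta/(t_2-t_1)^2$. For small $\kappa$ this again contradicts (K₊).

*Step 2: alternating sequences can be traced back.* Order both boundaries from the corner $(t_2,x_1)$ to the corner $(t_1,x_2)$, or from left to right for a strip. Let $z_0,\dots,z_n$ be an alternating sequence on the outflow boundary. Let $2\theta$ be smaller than the absolute value of each increment.

By Step 1, each peak $z_i$ can be joined to a point $z_i'$ of the inflow boundary by a path in $\{w>w(z_i)-\theta\}$. Each valley can be joined in the same way within $\{w<w(z_i)+\theta\}$. Consecutive paths are disjoint, so by planarity the $z_i'$ occur in the same order as the $z_i$. Their increments have the same signs and are smaller in absolute value by at most $2\theta$.

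This proves assertion 2. It also shows that the variation of $w$ on the outflow boundary of a rectangle is at most its variation on the inflow boundary. Since $w$ is absolutely continuous on almost every coordinate line, for each $r>0$ and almost every $(t,x)$,
$$\int_x^{x+r}\Big[|u-k|(\cdot,y)\Big]_{t}^{t+r}dy+\int_t^{t+r}\Big[|u^3-k^3|(s,\cdot)\Big]_x^{x+r}ds\le0 .$$
Multiply by $r^{-2}\chi(t,x)$ with $0\le\chi\in C_c^\infty$, integrate, and let $r\to0$. This gives assertion 1. ∎

An $a$-solution therefore satisfies the entropy inequality for every entropy in
$$\mathcal F=\{v^2/2\}\cup\{(v-k)_+:\ |k|\le a\}.$$
For solutions in $L^5_{\rm loc}$, mollification extends these inequalities to continuous compactly supported test functions $\zeta\ge0$ with $\zeta_t\in L^{5/3}$ and $\zeta_x\in L^5$.

### 5.3 One-sided bounds force classical behaviour

**Lemma 5.3.** *On an open set, let $g$ be continuous with $g_x=v$ and $g_t=-v^3$, where $v\in L^5_{\rm loc}$ and $v\ge-a$. Suppose $v$ satisfies the entropy inequalities for $\mathcal F$. Suppose also that $\phi_t+\phi_x^3\le0$ at those local maxima of $g-\phi$ where $\phi_x>-a$. Then $g$ is a viscosity solution.*

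*In particular, the potential of an $a$-solution is a viscosity solution on any open set where $u\ge-a$, and on any open set where $u\le a$.*

*Proof.* Since $g_x\ge-a$ and $g_t\le a^3$, at every local maximum of $g-\phi$ we have $\phi_x\ge-a$ and $\phi_t\le a^3$. This gives the subsolution inequality in the remaining case $\phi_x=-a$.

For the supersolution inequality we average over sublevel sets, an idea from [DOW]. Let $W=g-\phi$ have a strict local minimum $0$ at $z_0$, and write $(\tau,c)=(\phi_t,\phi_x)(z_0)$. Work in a small ball about $z_0$. For small $\theta$, the function $\zeta=(\theta-W)_+$ has compact support, which shrinks to $z_0$ as $\theta\to0$.

Let $\langle\cdot\rangle$ denote the average over $\{W<\theta\}$. The identity $\iint\nabla\zeta=0$ and the entropy inequalities tested with $\zeta$ give
$$\langle v\rangle=\langle\phi_x\rangle,\qquad\langle v^3\rangle=-\langle\phi_t\rangle,\qquad\big\langle q(v)(v-\phi_x)-\eta(v)(v^3+\phi_t)\big\rangle\le0 .$$
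For $\eta=v^2/2$ the last integrand is $\frac14v^5+O(1+v^4)$. As $v\ge-a$, it follows that $\langle|v|^5\rangle$ is bounded.

Along a sequence $\theta\to0$, the distributions of $v$ converge to a probability measure $\nu$ on $[-a,\infty)$. Moments of order at most four converge, and the fifth is lower semicontinuous. Hence $\int v\,d\nu=c$, $\int v^3d\nu=-\tau$, and for $\eta\in\mathcal F$,
$$\frac12\iint B_\eta\,d\nu\,d\nu=\int\big[q(v)(v-c)-\eta(v)(v^3+\tau)\big]d\nu\le0. \tag{5.1}$$

If $c\le a$, take $\eta=(v-c)_+$. Then (5.1) reads $(\tau+c^3)\int(v-c)_+d\nu\ge0$. If the integral is positive, then $\tau+c^3\ge0$. If it vanishes, then $\nu$ is the Dirac mass at $c$ and $\tau+c^3=0$.

If $c>a$, take $\eta=(v-a)_+$. By (4.2), $B_\eta\ge0$ on $[-a,\infty)^2$, with strict inequality when $w<a<v$. Since $\nu((a,\infty))>0$, (5.1) forces $\nu$ to be supported in $[a,\infty)$. Then (4.1) and (5.1) force $\nu$ to be a Dirac mass, so $\tau+c^3=0$.

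The last assertion follows from Lemma 5.2 and the symmetry $u\mapsto-u$. ∎

### 5.4 A single transition

**Lemma 5.4.** *Let $D=(0,T)\times(x_1,x_2)$ be bounded, let $x_1<x_1'<x_2$, and let $|c_0|\le a/2$. Consider $a$-solutions with the following property: for each $t\in[0,T]$ there is $X(t)\in[x_1',x_2]$ such that $w^{c_0}(t,\cdot)$ is nondecreasing on $[x_1,X(t)]$ and nonincreasing on $[X(t),x_2]$.*

*If the potentials of two such solutions agree on the inflow boundary, they agree in $D$. The functions $X$ need not be the same for the two solutions.*

*Proof.* For one such solution, put
$$w=w^{-a},\qquad\bar w(t,x)=\max_{x_1\le y\le x}w(t,y),\qquad d=\bar w-w\ge0,\qquad\bar h=h+d .$$
On $[x_1,X(t)]$ the slope of $w$ is at least $c_0+a\ge a/2$, so $d=0$ there. Consequently
$$u\le c_0\le a/2\quad\text{a.e. on }\{d>0\}. \tag{5.2}$$

*Step 1: $\bar w$ is locally constant, in both variables, on $\{d>0\}$.* Let $(t_0,x_0)\in D$ with $d(t_0,x_0)>0$, and define
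$$m_s(t)=\max_{x_1\le y\le x_0}\big(w(t,y)-sy\big).$$
Near $(t_0,x_0)$ we have $\bar w(t,x)=m_0(t)$. For $t$ in a fixed interval about $t_0$ and all small $|s|$, the maximum is attained only at interior points.

If $m_s-\psi(t)$ has a local maximum, we may apply (K₊) with $\phi=\psi(t)+(s-a)x+a^3t$. This gives
$$s\big(\psi'+a^3+(s-a)^3\big)\le0.$$
Thus $m_s(t)+(a^3+(s-a)^3)t$ is nonincreasing for $s>0$ and nondecreasing for $s<0$. Letting $s\to0$ from both sides shows that $m_0$ is constant. This is where the reversed inequality in (K₊) is used.

*Step 2: $\bar h$ is a viscosity solution in $D$.* By Step 1, for $\theta>0$ the function $(d-\theta)_+$ is locally Sobolev, with gradient $-\mathbf 1_{\{d>\theta\}}\nabla w$. Letting $\theta\to0$ gives $\nabla d=-\mathbf 1_{\{d>0\}}\nabla w$. Therefore $\bar h_x=\bar u$ and $\bar h_t=-\bar u^3$, where
$$\bar u=u\ \text{ on }\{d=0\},\qquad\bar u=-a\ \text{ on }\{d>0\}.$$
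Since $\bar w$ is nondecreasing in $x$, we have $\bar u\ge-a$.

Let $\eta\in\mathcal F$, and add constants so that $\eta(-a)=q(-a)=0$. Then $\eta(u)w_t+q(u)w_x=B_\eta(u,-a)$. Test the entropy inequality for $u$ with $\chi\,(1-d/\theta)_+$, where $0\le\chi\in C_c^\infty(D)$:
$$0\le\iint(1-d/\theta)_+\big(\eta(u)\chi_t+q(u)\chi_x\big)+\frac1\theta\iint_{\{0<d<\theta\}}\chi\,B_\eta(u,-a).$$
The last integrand is nonpositive by (5.2). Indeed, (4.1) gives $\frac14(u+a)^4(u-a)\le0$. In (4.2), a nonzero value requires $k<u\le a/2$, and then $u-a+k<0$.

Letting $\theta\to0$ gives the entropy inequality for $\bar u$.

Now suppose $\bar h-\phi$ has a local maximum with $\phi_x>-a$. By Step 1, $d=0$ at that point. Since $h\le\bar h$, the function $h-\phi$ also has a local maximum there, and (K₊) gives $\phi_t+\phi_x^3\le0$. So Lemma 5.3 applies to $\bar h$.

*Step 3: recovering $h$.* Let $h_1,h_2$ be as in the statement. Then $\bar h_1=\bar h_2$ on the inflow boundary, hence in $D$ by Step 2 and Lemma 5.1. So the two solutions have the same $\bar w$.

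Let $\Omega\subset D$ be the open set on which $\bar w$ is locally constant. By Step 1, $d_1=d_2=0$ on $D\setminus\Omega$, so $h_1=h_2$ there.

Almost everywhere in $\Omega$, either $d_i>0$ and (5.2) holds, or $d_i=0$ and $u_i=\bar u_i=-a$. Thus $u_i\le a/2$ in $\Omega$, and both $h_i$ are viscosity solutions there by Lemma 5.3. A second application of Lemma 5.1 gives $h_1=h_2$. ∎

By symmetry, Lemma 5.4 also holds with "nondecreasing" and "nonincreasing" exchanged.

### 5.5 Conclusion

If $u_0$ has bounded variation, the coarea formula shows that $u_0-c$ has finitely many sign changes for almost every $c$. So in all cases there is $|c_0|\le a/2$ for which $w^{c_0}(0,\cdot)$ has finite lap number.

Let $h_1,h_2$ be potentials of two $a$-solutions, equal at $t=0$. By Lemma 5.2, the lap numbers stay finite. By continuity and translation in time, it is enough to prove that $h_1=h_2$ for a short time.

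Let $N$ be the initial lap number. If $N=0$, Lemma 5.2 gives $u_1=u_2=c_0$.

Otherwise $w^{c_0}(0,\cdot)$ is monotone and nonconstant on $N$ consecutive intervals, with alternating directions $s_1,\dots,s_N\in\{\pm1\}$. In the $j$-th interval choose $p_j<r_j<r_j'<p_j'$ such that the increments over $[p_j,r_j]$ and $[r_j',p_j']$ are nonzero, and hence have sign $s_j$. These $2N$ strict inequalities persist for both solutions on some time interval $[0,T]$.

For $t\le T$ there are at most $N$ intervals of monotonicity. The strict inequalities force there to be exactly $N$, with the $j$-th having direction $s_j$ and containing $[r_j,r_j']$.

We now proceed from left to right, for $0\le t\le T$.

- On $x<r_1'$ we have $s_1(u_i-c_0)\ge0$. Lemmas 5.3 and 5.1 give $h_1=h_2$ there.
- Suppose $h_1=h_2$ for $x\le r_j'$, with $j<N$. Lemma 5.4 on $(0,T)\times(r_j,r_{j+1}')$ extends the equality to $x\le r_{j+1}'$.
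- On $x>r_N$ we have $s_N(u_i-c_0)\ge0$. Lemmas 5.3 and 5.1 on $(0,T)\times(r_N,R)$, with $R$ arbitrary, give equality there.

This proves Theorem B(1), and with it Theorem A(2). ∎

## 6. Proof of Theorem C

For a general flux the cubic term in $P$ does not cancel, and we need a uniform $L^\infty$ bound to absorb it. We obtain one from the lowest eigenvalue of a Schrödinger operator with potential $u$. This is suggested by the isospectrality of KdV [GGKM], although no integrability is needed.

### 6.1 Normalization and smoothing

Replace $u$ by $(u-m_-)/\Delta$, pass to the frame of speed $f'(m_-)$, and use the space and time units $\varepsilon/(M\Delta)$ and $\varepsilon/(M\Delta)^2$. The problem becomes
$$u_t+f(u)_x=u_{xx}+\alpha u_{xxx},\qquad0\le u_0\le1,\quad|u_0'|\le1,\quad|\alpha|\le c_*\le1,$$
with $f(0)=f'(0)=0$ and $|f''|\le1$ on $[-1,2]$. We must show that $-\frac12\le u\le\frac32$. We may modify $f$ outside $[-1,2]$ so that $|f'|\le3$ and all higher derivatives are bounded.

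The linear kernel has Fourier transform $\widehat G_t=e^{-t\xi^2-i\alpha t\xi^3}$. Carlson's inequality $\|G\|_1^2\le C\|\widehat G\|_2\|\widehat G'\|_2$ gives
$$\|G_t\|_1\le Ct^{-1/4},\qquad\|\partial_xG_t\|_1\le Ct^{-3/4}\qquad(0<t\le1).$$
Duhamel's formula and the singular Gronwall inequality then give, with absolute constants,
$$\|u_x(t)\|_\infty\le Ct^{-1/4}\quad(t\le1),\qquad\|u_x(t+1)\|_\infty\le C\|u(t)\|_\infty\quad(t\ge0). \tag{6.1}$$
Mollifying the equation at scale $r=t^{1/3}$ and using the first bound, we get
$$\|u(t)-u_0\|_\infty\le C\big(r^{-2}t^{3/4}+rt^{-1/4}\big)\le Ct^{1/12}\qquad(t\le1). \tag{6.2}$$
Estimate (6.2) holds in particular for the linear flow. The usual contraction argument therefore yields a unique global mild solution in $C([0,\infty);L^\infty)$, smooth for $t>0$.

It suffices to prove the bound for periodic data. Indeed, reflecting $u_0|_{[-n,n]}$ gives periodic data with the same range and Lipschitz constant. By (6.1) and (6.2), a subsequence of the corresponding solutions converges locally uniformly to the mild solution with datum $u_0$.

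### 6.2 A spectral maximum principle

Let $u$ be periodic, and suppose that $-1\le u\le2$ on $[0,T]$. Put $\gamma=6c_*$, and assume $\gamma\le1/3$.

Let $\lambda(t)$ be the lowest periodic eigenvalue of $-\gamma\partial_x^2+u(t)$, with positive normalized eigenfunction $\psi$. The eigenvalue is simple, continuous for $t\ge0$, and smooth for $t>0$. It lies in $[\min u,\max u]$.

**Claim.** *$\lambda$ is nondecreasing on $[0,T]$.*

Set $V=u-\lambda$, $g=\psi^2$ and $z=\psi_x/\psi$. The eigenvalue equation gives
$$g_x=2zg,\qquad V=\gamma(z_x+z^2),\qquad g_{xx}=2(z^2+V/\gamma)g,\qquad\gamma g_{xxx}=4Vg_x+2V_xg .$$
At a maximum of $|z|$ we have $z_x=0$. Since $V\le3$, it follows that
$$|z|\le\sqrt{3/\gamma}. \tag{6.3}$$

We have $\dot\lambda=\int gu_t$, with integrals over one period. We estimate its three terms.

*Convection.* Since $\int g_x=0$ and $\int g_xV=2\gamma\int\psi_x\psi_{xx}=0$,
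$$-\int g\,f(u)_x=\int g_x\big(f(u)-f(\lambda)-f'(\lambda)V\big)\ge-\int|z|V^2g .$$

*Diffusion.* Integration by parts gives $\int z^2z_xg=-\frac23\int z^4g$. Hence
$$\int gu_{xx}=\int g_{xx}V=\frac2\gamma\int V^2g+\frac{2\gamma}3\int z^4g .$$

*Dispersion.* Since $6|\alpha|\le\gamma$,
$$\alpha\int gu_{xxx}=-\alpha\int g_{xxx}V=-\frac{3\alpha}\gamma\int V^2g_x\ge-\int|z|V^2g .$$

Adding these and using (6.3),
$$\dot\lambda\ge2\big(\gamma^{-1}-\sqrt{3/\gamma}\big)\int V^2g\ge0 .$$
This proves the claim.

As $\lambda(0)\ge0$, we obtain $u\ge\gamma z_x$. By (6.3), $\int_Ju(t,x)\,dx\ge-2\sqrt{3\gamma}$ for every interval $J$.

By (6.2), there is an absolute $t_0\in(0,1]$ such that $-\frac12\le u\le\frac32$ for $t\le t_0$. For $t_0\le t\le T$, (6.1) gives $|u_x|\le C_1$ with $C_1$ absolute. Averaging over intervals of length $\gamma^{1/4}$ yields
$$u\ge-(2\sqrt3+C_1)\gamma^{1/4}\ge-\tfrac12,$$
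provided $c_*$ is small enough.

The function $1-u$ solves an equation of the same form, with flux $-f(1-\cdot)$. The same argument gives $u\le\frac32$. Thus the bound $-1\le u\le2$ improves itself to $-\frac12\le u\le\frac32$. By continuity the latter holds for all time, which proves (1.5).

### 6.3 Identification of the limit

Return to the original variables. By (1.5), condition (2.2) holds, and every limit $h$ of the potentials is Lipschitz.

At a strict local maximum of $h-\phi$, the slope $\phi_x$ lies in the interval in (1.5). Nearby, $\phi_x\in[m_--\Delta,m_++\Delta]$ and $|p|\le3\Delta$. Take $\ell=M$ in Lemma 2.1. Then
$$P\ge p^2\Big(-\frac M2+M-\frac32|\alpha|M^2\Delta\Big)\ge0 .$$
So $h$ is a viscosity subsolution of $h_t+f(h_x)=0$. Applying this to $-h^\varepsilon$, with flux $-f(-\,\cdot)$, shows that $h$ is also a supersolution.

The Lipschitz viscosity solution with datum $\int_0^xu_0$ is unique, and its $x$-derivative is the Kruzhkov solution [CL, KR]. This proves weak-$*$ convergence of the whole family.

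For strong convergence, (6.1) and one more differentiation of Duhamel's formula show that $\varepsilon u_x$ and $\varepsilon^2u_{xx}$ are uniformly bounded for $t\ge C\varepsilon$. Identity (3.1) holds with $\frac34u^4$ replaced by $\int_0^uvf'(v)\,dv$. Testing it with a cutoff bounds $\varepsilon u_x^2$ in $L^1_{\rm loc}(\{t>0\})$. Next,
$$(\tfrac12u_x^2)_t+\big(f'(u)u_x^2+\tfrac32\delta u_{xx}^2\big)_x=\mathcal L(\tfrac12u_x^2)-\varepsilon u_{xx}^2+f'(u)u_xu_{xx}.$$
Multiplying by $\varepsilon^2$ times a cutoff and using Young's inequality bounds $\varepsilon^3u_{xx}^2$ in the same space. Lemma 2.2 and (1.5) complete the proof. ∎

## 7. Proofs of the corollaries

**Corollary D.** The hypothesis says that $\operatorname{osc}u_0\le3a$. The Kruzhkov solution is bounded and in $BV_{\rm loc}$, and its jumps have size at most $3a$.

Its downward jumps satisfy $u_r\ge-u_l/2$. If $u_r<-a$, then $u_l>2a$ and the size would exceed $3a$. So all downward jumps are admissible, and by symmetry so are the upward ones. Theorem B identifies this solution with the limit.

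For $u_l>2a$, the step $(u_l,a-u_l)$ is admissible, so it is the limit for its own datum. It violates Oleinik's condition, and its size tends to $3a$ as $u_l\downarrow2a$. This proves optimality. ∎

**Corollary E.** We recall the Riemann solution of [JMS] for $u_-\ge0$; the case $u_-<0$ is symmetric. If $u_-\le2a$ or $u_+\ge-a$, it is Oleinik's solution. Otherwise it is the jump from $u_-$ to $a-u_-$, followed by the classical shock or rarefaction from $a-u_-$ to $u_+$. All its jumps are admissible, so it is an $a$-solution by B(3).

The functions $u^\varepsilon(t,x)=U(t/\varepsilon,x/\varepsilon)$ solve (1.1). Their data converge to the Riemann datum and satisfy (1.3) in case 1 and (1.4) in case 2. By Theorems A–C, $u^\varepsilon\to R(x/t)$ in $L^2_{\rm loc}$. Convergence of the potentials also gives $u^\varepsilon(1,\cdot)\rightharpoonup R$ weakly in $L^2_{\rm loc}$.

For $\frac12\le t\le1$, the density and flux in (3.1), or in its analogue for general $f$, are bounded in $L^\infty_tL^1_{\rm loc}$. So for $0\le\chi\in C_c^\infty(\mathbb R)$ and $\frac12\le s\le1$,
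$$\int\chi\,u^\varepsilon(1,x)^2\,dx\le\int\chi\,u^\varepsilon(s,x)^2\,dx+C(1-s).$$
Average over $s\in(1-\theta,1)$, let $\varepsilon\to0$, and then let $\theta\to0$. This gives
$$\limsup_{\varepsilon\to0}\int\chi\,u^\varepsilon(1,x)^2\,dx\le\int\chi R^2\,dx.$$
Hence $u^\varepsilon(1,\cdot)\to R$ strongly in $L^2_{\rm loc}$. Taking $\varepsilon=1/t$ finishes the proof. ∎
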